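# An injective proof of Stanley's inequality for all posets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_k$ count the linear extensions of a finite poset that put a fixed element in position $k$. Stanley proved in 1981 that $N_k^2\ge N_{k-1}N_{k+1}$. Injective proofs were known for posets of width two. For general posets, Chan, Pak and Panova conjectured that the defect $N_k^2-N_{k-1}N_{k+1}$ is not in #P.

We construct an explicit polynomial-time injection for all posets, after multiplying both sides by a common factor. It shows that the defect times an explicit power of $2$ is in #P. We then remove the factor. The resulting injection has polynomial-size circuits unconditionally, and it runs in polynomial time under the standard hypothesis prBPP = prP. Under that hypothesis the conjecture is therefore false. The last two conclusions also hold for the XYZ inequality and for the log-concavity of the numbers of forests in a graph.

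## 1. Introduction

Let $P$ be a poset with $n$ elements and let $x\in P$. A linear extension is an order-preserving bijection $L:P\to\{1,\dots,n\}$. Let $\mathcal N_j$ be the set of linear extensions with $L(x)=j$, and let $N_j=|\mathcal N_j|$. Stanley's inequality [Sta81] says that
$$\varphi(P,x,k):=N_k^2-N_{k-1}N_{k+1}\ \ge\ 0 .$$

### Previous results

Chung, Fishburn and Graham [CFG80] gave an injective proof for posets of width two. Chan, Pak and Panova [CPP21] extended it to the Kahn–Saks inequality for two elements in the same chain of such a poset.

For general posets, the known proofs use:

- the Alexandrov–Fenchel inequality [Sta81];
- the combinatorial atlas [CP21];
- spectral expansion [LLO25];
- a coupling built from Fishburn's inequality [Vir26].

None of these gives an efficient injection. In particular, the transition rates in [Vir26] are ratios of exact numbers of linear extensions. Finding an injective proof is posed as a major open problem in [CPP22].

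Call an injection *efficient* if the map, the membership test for its image, and its inverse are all computable in polynomial time. An efficient injection puts the defect in #P, since the defect counts the complement of the image. Membership in #P is the formal meaning of "combinatorial interpretation" in [Pak22]. The expected answer has been negative.

**Conjecture** ([CPP21, §9.7], [Pak22, Conj. 6.3], [CP23b, §9]). $\varphi\notin\#\mathsf P$.

Chan and Pak [CP23a] proved the analogous statement when at least two further elements have prescribed positions, assuming that the polynomial hierarchy does not collapse. Their method shows that deciding equality is hard. It cannot apply to $\varphi$, whose vanishing is decidable in polynomial time by [SvH23].

### New results

**Theorem 1.** There are a polynomial $m=m(n)$ and an explicit efficient injection
$$\mathcal N_{k-1}\times\mathcal N_{k+1}\times C\ \longrightarrow\ \mathcal N_k\times\mathcal N_k\times C,\qquad C=(\mathcal N_k\cup\mathcal N_{k+1})\times\{0,1\}^m,$$
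for all $(P,x,k)$. Moreover, $2^m\varphi\in\#\mathsf P$.

The proof is self-contained and unconditional. It does not assume Stanley's inequality or any correlation inequality.

The hypothesis prBPP = prP says that every promise problem solvable in randomized polynomial time is solvable in deterministic polynomial time. It holds if some problem in $\mathsf{DTIME}(2^{O(n)})$ needs circuits of size $2^{\Omega(n)}$ [IW97], and it is widely believed.

**Theorem 2.**

(a) There are injections $\mathcal N_{k-1}\times\mathcal N_{k+1}\to\mathcal N_k\times\mathcal N_k$ which, together with their image tests and inverses, are computed by Boolean circuits of polynomial size. The circuits depend only on $n$ and take $(P,x,k)$ as part of their input. In particular, $\varphi\in\#\mathsf P/\mathrm{poly}$.

(b) If prBPP = prP, these injections can be chosen to be efficient, and $\varphi\in\#\mathsf P$.

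Thus the Conjecture implies prBPP ≠ prP. Extending the theorem of [CP23a] to $\varphi$ would show that either the polynomial hierarchy collapses or derandomization fails.

The method behind Theorem 2 applies to two other inequalities.

**Theorem 3.** Both parts of Theorem 2 hold for the following inequalities and their defects.

(i) Shepp's XYZ inequality [She82], $e(P_{xy})\,e(P_{xz})\le e(P)\,e(P_{xyz})$. Here $x,y,z$ are pairwise incomparable, $e$ counts linear extensions, and the subscripts add the relation $x\prec y$, the relation $x\prec z$, or both.

(ii) The Adiprasito–Huh–Katz inequality [AHK18], $I_{k-1}I_{k+1}\le I_k^2$, where $I_j$ counts the $j$-edge forests in a graph.

Pak conjectured that the defect in (i) is not in #P [Pak22, §6]. The question for (ii) is raised in [Pak19] and [IP22, §9.1].

We do not prove $\varphi\in\#\mathsf P$ unconditionally, and we do not settle the corresponding question for the Kahn–Saks inequality.

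### Method and credits

We couple two random walks on linear extensions whose positions are offset by one. The coupled walks become pointwise ordered, except on a small set of coin sequences. This set does not depend on the order relation and can be compressed explicitly. Running one walk backwards and the other forwards gives the injection, and compression repairs the exceptional cases. For Theorem 2, we remove an obvious partial bijection, show that the rest of the inequality has inverse-polynomial slack, and match the remaining objects by approximate rank.

The walk is the usual adjacent transposition chain [BD99]. Our analysis draws on Wilson's height functions [Wil04], Huber's bounding chains [Hub06] and Fill's use of time reversal [Fil98]. The ideas of coupling nested prefixes and of comparing how often $x$ is adjacent to a comparable element are due to Virtanen [Vir26]. Ranking by approximate counting is a known technique in data compression [TVZ05].

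## 2. Elementary facts

Let $\mathcal U_j\subseteq\mathcal N_j$ consist of the extensions in which $x$ is immediately followed by an element above it. Let $\mathcal D_j\subseteq\mathcal N_j$ consist of those in which $x$ is immediately preceded by an element below it. Write $U_j$ and $D_j$ for their sizes.

**(F1)** Swapping $x$ with the next element is a bijection $\mathcal N_j\setminus\mathcal U_j\to\mathcal N_{j+1}\setminus\mathcal D_{j+1}$, for $1\le j<n$.

**(F2)** Suppose $f$ elements lie below $x$ and $f'$ lie above it. Then $N_j>0$ if and only if $f<j\le n-f'$. To construct a member of $\mathcal N_j$, list the elements below $x$, then those incomparable to $x$, then those above $x$, and insert $x$ into the middle part.

**(F3)** If $N_j,N_{j+1}>0$, then $N_{j+1}\le nN_j$ and $N_j\le nN_{j+1}$.

Indeed, in $L\in\mathcal N_{j+1}$ some element before $x$ is incomparable to $x$, by (F2). Move the last such element to just after $x$. It passes only $x$ and elements below $x$, so the result lies in $\mathcal N_j$. This map is at most $n$-to-one. The second inequality is dual.

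**(F4)** Fix $v\ne x$ and consider the extensions with $x$ at $j$ and $v$ at $j+1$. There are none if $v\prec x$ or if some $y$ satisfies $x\prec y\prec v$. Otherwise, glue $x$ and $v$ into one element inheriting the relations of both. The extensions then correspond bijectively to those of the glued poset with the glued element at $j$. The dual statement holds for $v$ immediately before $x$.

In particular, we can decide in polynomial time whether $\mathcal U_j$ or $\mathcal D_j$ is nonempty, and find a member if it is.

## 3. The coupling

Fix $1\le p<n$. For $s\in\{0,1\}$, let $\Omega_s$ be the set of order-preserving bijections $P\to\{1-s,\dots,n-s\}$ that put $x$ at $p$ or $p+1$. Thus $\Omega_0=\mathcal N_p\cup\mathcal N_{p+1}$, and $\Omega_1$ is $\mathcal N_{p+1}\cup\mathcal N_{p+2}$ shifted down by one.

For $t\in\mathbb Z$, define an involution $\tau_t$ of $\Omega_s$. It exchanges the elements at $t$ and $t+1$ if both positions are occupied and the result lies in $\Omega_s$. Otherwise it does nothing.

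Fix $s$. A *state* is a pair $(g,h)\in\Omega_0\times\Omega_s$. Put
$$d_t=\#\{v:\ g(v)\le t<h(v)\},\qquad \Delta_t=d_{t-1}+d_{t+1}-2d_t .$$
We use three immediate properties.

- $d_t=0$ for $t\le0$ and for $t\ge n-s$.
- All $d_t$ vanish if and only if $h\le g$ pointwise. For $s=0$ this means $h=g$.
- Applying $\tau_t$ to either coordinate changes no $d_j$ with $j\neq t$.

Call $t$ *frozen* if either $g(x)=h(x)=p$ and $t=p-1$, or $g(x)=h(x)=p+1$ and $t=p+1$.

**Lemma 4.** Given a state $(g,h)$ and $t$, one can compute in polynomial time bits $a,b$ such that:

1. $\Delta_t\ge-1$ in both states $(\tau_t^{a+c}g,\ \tau_t^{b+c}h)$, $c\in\{0,1\}$;
2. $\Delta_t\ge0$ in the state with $c=0$, unless $t$ is frozen in $(g,h)$.

*Proof.* If $t\le0$ or $t\ge n-s$, then $d_t=0$ in every state and we take $a=b=0$. Otherwise, in any given state, let $u,u'$ be the elements at $t,t+1$ in $g$, and let $w,w'$ be those in $h$. Put $\chi(v)=1$ if $g(v)<h(v)$, and $\chi(v)=0$ otherwise. Summing the contributions of individual elements gives
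$$\Delta_t=[\chi(u')-\chi(u)]+[\chi(w)-\chi(w')].\tag{1}$$
Replacing $(g,h)$ by $(-h,-g)$ and $P$ by its dual exchanges the two brackets. We use this symmetry and the following observation.

$(*)$ *If $\chi(u)=1$, $\chi(u')=0$ and $u'\ne w'$, then applying $\tau_t$ to $g$ lowers $d_t$ by one.*

Indeed, $h(u')\le t<h(u)$, so $u$ and $u'$ are incomparable. The exchange moves each of them to a position weakly between its positions in $g$ and $h$. Hence $x$ stays in $\{p,p+1\}$, and the exchange is allowed. It removes $u$ from the set counted by $d_t$ and does not add $u'$.

Now consider the four states $(\tau_t^ig,\tau_t^jh)$, where $i,j\in\{0,1\}$.

Suppose one of them has $\Delta_t=-2$. In that state $\chi(u)=\chi(w')=1$ and $\chi(u')=\chi(w)=0$, so $u'\neq w'$ and $u\ne w$. By $(*)$ and its dual, applying $\tau_t$ to either coordinate alone gives $\Delta_t=0$. Choose $a,b$ so that these two states are the outcomes.

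Otherwise all four states have $\Delta_t\ge-1$. Choose $a,b$ so that the outcome $c=0$ minimizes $d_t$, and suppose that this outcome has $\Delta_t=-1$. By symmetry we may assume that the first bracket in (1) is $-1$ and the second is $0$. Minimality and $(*)$ force $u'=w'$. Hence $\chi(w)=\chi(w')=0$ and $w\ne u$. It follows that $h(u)\ge t+2$ and $g(w)\ge t+2$, so $u'$ is incomparable to both $u$ and $w$.

Exchange positions $t,t+1$ in both coordinates. This moves $u$ and $w$ towards their positions in the other coordinate, moves $u'$ to $t$ in both, and lowers $d_t$ by one. By minimality the result is not a state. The only possible reason is that $u'=x$ and $t=p-1$. Then $t$ is frozen and $\tau_t$ fixes both coordinates, so this outcome is the original state. ∎

Break ties in this construction lexicographically. We call the resulting transition the *move at $t$ with coin $c$*, and we call $c=0$ *heads*. Moves have two properties.

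**(M1)** After a move at $t$ we have $d_t\le\max(d_{t-1},d_{t+1})$. So $\max_t d_t$ never increases, and the relation $h\le g$ is preserved.

**(M2)** By choosing the coin we can prescribe the exponent of $\tau_t$ applied to $g$. Alternatively, we can prescribe the exponent applied to $h$. For a fixed starting state and a fixed sequence of positions, the map from coin sequences to the exponent sequences of either coordinate is therefore a bijection.

A *schedule* is a sequence of positions at which moves are made.

**Lemma 5.** Given $n,p,r$, one can construct a schedule of length $T=\mathrm{poly}(n,r)$, with $T\ge r$, and a set $\mathrm{Bad}\subseteq\{0,1\}^T$ with the following properties.

1. From any state, every coin sequence outside Bad leads to a state with $h\le g$.
2. $|\mathrm{Bad}|\le2^{T-r}$.
3. Membership in Bad, the lexicographic rank in Bad, and the inverse of the rank are computable in time $\mathrm{poly}(n,r)$.

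Also, there is an explicit schedule of length $O(n^4)$ on which the all-heads sequence leads from any state to one with $h\le g$.

*Proof.* We first construct a *block* of moves. Let $M=\max_t d_t$ at the start of the block, and suppose $M>0$. Keep $M$ fixed and follow the set $S=\{t:d_t=M\}\subseteq[1,n-1]$. By Lemma 4, after a move at $t$ we can have $t\in S$ only if at least one of $t\pm1$ is in $S$. If the coin is heads and $t$ is not frozen, both must be in $S$.

*Left phase.* Skip this phase if $p\le2$. Otherwise repeat the sweep $t=1,2,\dots,p-2$ a total of $4n^2$ times. None of these positions is ever frozen.

Start a token at $\ell=1$. When a move is made at $t$ and $\ell\in\{t,t+1\}$, put the token at $t+1$ on heads and at $t$ on tails. By the rules above, $S$ never contains a position smaller than $\ell$. The phase *succeeds* if it ends with $\ell=p-1$.

Let $q=p-1$, and let $(\pi_1,\dots,\pi_q)$ be the law of the token under fair coins. A move at $t$ replaces $\pi_t$ and $\pi_{t+1}$ by their average. So the vector stays nonincreasing, and $\pi_q$ never decreases. The move raises the mean of the token by $(\pi_t-\pi_{t+1})/2$.

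When a sweep reaches $t$, the entry $\pi_t$ is at least its value at the start of the sweep, and $\pi_{t+1}$ is unchanged. So a sweep raises the mean by at least the starting value of $(\pi_1-\pi_q)/2$. This is at least $1/(4q)$ as long as $\pi_q<1/(2q)$. The mean lies in $[1,q]$, so the phase succeeds with probability at least $1/(2n)$.

*Right phase.* Do the mirror image, with sweeps $t=n-1,\dots,p+2$. If both phases succeed, then $S\subseteq\{p-1,p,p+1\}$.

*Central phase.* Make moves at $p-1,\ p+1,\ p,\ p-1,\ p+1$. This phase succeeds if all five coins are heads.

Suppose all three phases succeed. The first two central moves do not move $x$, and at most one of the two positions is frozen. So after them, one of $p\pm1$ is outside $S$. The third move then removes $p$ from $S$. Now neither $p-1$ nor $p+1$ has a neighbour in $S$, and the last two moves leave $S$ empty.

Call the block *good* if all three phases succeed. A block has length $O(n^3)$. Whether it is good depends only on its coins, and it is good with probability at least $1/(128n^2)$. A good block lowers $\max_t d_t$ if this is positive. Since $\max_t d_t\le n$, any $n$ good blocks give $h\le g$. The all-heads block is good, which proves the last assertion of the lemma.

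For the schedule, take $n$ groups of $128n^2(r+n)$ blocks. Let Bad consist of the coin sequences for which some group has no good block. Its density is at most $ne^{-(r+n)}\le2^{-r}$.

Bad is recognized by an automaton with polynomially many states, which stores the time, the token and a few flags. Dynamic programming therefore counts the members of Bad with any given prefix. This gives the rank and its inverse. ∎

**Corollary 6.**

(a) If $\mathcal N_p\cup\mathcal N_{p+1}$ is nonempty, one can sample from it within total variation distance $2^{-r}$ of uniform in time $\mathrm{poly}(n,r)$. One can also compute a sequence of $O(n^4)$ involutions $\tau_t$ joining any two of its members.

(b) Suppose $N_{k-1}N_{k+1}>0$. Let $V$ be a set of elements above $x$, and let $U^V_j$ count the members of $\mathcal N_j$ in which $x$ is immediately followed by an element of $V$. Then
$$\frac{N_{k-1}}{N_{k-1}+N_k}\le\frac{N_k}{N_k+N_{k+1}},\qquad \frac{U^V_{k-1}}{N_{k-1}+N_k}\le\frac{U^V_k}{N_k+N_{k+1}}.\tag{2}$$

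*Proof.* Use fair coins. By (M2), the exponents applied to either coordinate are uniform and independent of the starting state. A coordinate that starts uniform therefore stays uniform.

For (a), take $s=0$. Start $g$ at an extension given by (F2) and apply the schedule with random exponents. Coupled to a uniform $h$, it ends equal to $h$ with probability at least $1-2^{-r}$. To join two extensions, use the all-heads schedule to bring them together, and reverse one of the two paths.

For (b), take $s=1$, $p=k-1$, and a uniform starting state. If $h\le g$ and $g(x)=k-1$, then $h(x)=k-1$. If in addition $g(v)=k$ for some $v\succ x$, then $h(v)=k$. So both inequalities hold up to an error $2^{-r}$. Let $r\to\infty$. ∎

The first inequality in (2) is Stanley's inequality.

## 4. Proof of Theorem 1

We first dispose of two cases, both recognizable in polynomial time.

If $N_{k-1}N_{k+1}=0$, the injection is empty and $\varphi=N_k^2$. From now on assume $N_{k-1}N_{k+1}>0$. Then $N_k>0$ by (F2).

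If $U_k=D_k=0$, then (F1) gives injections from $\mathcal N_k$ to $\mathcal N_{k-1}$ and to $\mathcal N_{k+1}$. By (2) both are bijections. Their inverses give the required map, and $\varphi=0$.

Assume therefore that $U_k+D_k>0$. Take $s=1$ and $p=k-1$, and identify $\Omega_1$ with $\mathcal N_k\cup\mathcal N_{k+1}$. Under this identification, $h\in\mathcal N_k$ means $h(x)=k-1$. Call a state

- *positive* if $g(x)=k$ and $h(x)=k-1$;
- *negative* if $g(x)=k-1$ and $h(x)=k$.

A state with $h\le g$ is never negative.

**Lemma 7.** From any state, one can compute in polynomial time a sequence of $O(n^4)$ moves leading to a positive state.

*Proof.* First reach $h\le g$ by Lemma 5. The rest of the argument uses only (M1), (M2) and Corollary 6(a). These are invariant under replacing $(g,h)$ by $(n-h,n-g)$, $P$ by its dual, and $k$ by $n+1-k$. This symmetry preserves positivity and exchanges $U_k$ with $D_k$. So we may assume $U_k>0$.

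By (F4), find a member of $\Omega_1$ with $x$ at $k-1$ and some $v\succ x$ at $k$. Move the set $W=\{w:w\succeq v\}$ to the end, keeping the relative orders within $W$ and within its complement. Call the result $h^*$. In $h^*$, the set $W$ occupies positions $q,\dots,n-1$ for some $q\ge k$, and $h^*(v)=q$. The element $v$ is incomparable to all elements at positions $k,\dots,q-1$. Now make the following moves.

1. Bring $h$ to $h^*$, using (M2) and Corollary 6(a) for $\mathcal N_k\cup\mathcal N_{k+1}$.
2. Since $g\ge h$, positions $q,\dots,n$ of $g$ hold $W$ and one further element $y$. As $W$ is an up-set, $y$ is incomparable to the members of $W$ that precede it. Bring $y$ to position $q$ in $g$ by moves at positions $\ge q$. Since $v$ is the minimum of $W$, we now have $g(v)=q+1$ and still $h(v)=q$.
3. Bring $v$ to position $k$ in $h$ by moves at $q-1,\dots,k$. These leave $g(v)=q+1$ and $h(x)=k-1$ unchanged.

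If $g(x)=k$, the state is positive. Otherwise $g(x)=k-1$. Let $y'$ be the element at position $k$ in $g$. Then $y'\notin\{x,v\}$ and $h(y')\le k$, so $y'$ precedes $x$ in $h$. Thus $y'$ is incomparable to $x$. Make the move at $k-1$ that exchanges them in $g$. It fixes $h$, because $x\prec v$. The resulting state is positive. ∎

**Control words.** Fix a polynomial bound $r_0$ for the number of moves in Lemma 7, and let $\lambda$ be the least integer with $2^\lambda>n$. Put $r=r_0(\lambda+1)$, and take the schedule of length $T$ from Lemma 5.

A *control word* consists of $T$ coins for this schedule, followed by $r_0$ further moves. Each further move is specified by a position in $[0,2^\lambda)$ and a coin. Moves at position $n$ do nothing and serve as padding. Control words form the set $R=\{0,1\}^m$, where $m=T+r$. Adding unused bits makes $m$ a polynomial in $n$ alone.

Let $Z=\Omega_0\times\Omega_1\times R$. Each $z=(g,h,c)\in Z$ determines a trajectory from $(g,h)$ to a final state $(g',h')$. Let $c_0$ be the word $c$ with each coin replaced by the exponent (mod 2) applied to the first coordinate at that move. Define $c_1$ in the same way for the second coordinate. Set
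$$\alpha(z)=(g',h,c_0),\qquad \beta(z)=(g,h',c_1).$$
Both maps are efficient permutations of $Z$. To invert $\alpha$, undo the involutions recorded in $c_0$ to recover $g$. Then replay the trajectory from $(g,h)$, recovering the coins one at a time. The map $\beta$ is inverted in the same way.

**Repairing the exceptions.** Let $Z^+$ and $Z^-$ be the sets of $z\in Z$ whose final states are positive and negative, respectively. We construct an efficient injection $\iota:Z^-\to Z^+$.

Let $(g,h,c)\in Z^-$. The first $T$ bits of $c$ lie in Bad. Write their rank in Bad using $T-r$ bits, and append the last $r$ bits of $c$. This gives a word $\tilde c$ of length $T$. Run the schedule from $(g,h)$ with coins $\tilde c$. Let $e$ be the $r$-bit word describing the moves that Lemma 7 supplies from the state reached. Define
$$\iota(g,h,c)=(g,h,\tilde c\,e)\in Z^+ .$$
The word $\tilde c$ determines $c$ in polynomial time. To test membership in the image, decode a candidate preimage, check that it lies in $Z^-$, and apply $\iota$. So $\iota$ is efficient.

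**Counting.** The difference $|Z^+|-|Z^-|$ is the number of $z$ with $h'\in\mathcal N_k$ minus the number with $g'\in\mathcal N_{k-1}$. Since $\alpha$ and $\beta$ are permutations,
$$|Z^+|-|Z^-|=2^m\big[(N_{k-1}+N_k)N_k-N_{k-1}(N_k+N_{k+1})\big]=2^m\varphi .$$
Thus $2^m\varphi=|Z^+\setminus\iota(Z^-)|$. This set is recognizable in polynomial time, so $2^m\varphi\in\#\mathsf P$.

**The injection.** Let $\sigma$ be the involution of $Z$ that exchanges each $z\in Z^-$ with $\iota(z)$ and fixes everything else. Put $\Phi=\beta\circ\sigma\circ\alpha^{-1}$. This is an efficient permutation of $Z$, and
$$\Phi(\mathcal N_{k-1}\times\Omega_1\times R)\ \subseteq\ \Omega_0\times\mathcal N_k\times R.\tag{3}$$
Indeed, suppose the trajectory of $z$ ends with $g'(x)=k-1$. Either $h'(x)=k-1$ and $\sigma z=z$, or $z\in Z^-$ and $\sigma z\in Z^+$. In both cases the trajectory of $\sigma z$ ends with its second coordinate in $\mathcal N_k$.

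Given $g\in\mathcal N_{k-1}$, $h\in\mathcal N_{k+1}$ and $(b,w)\in C=\Omega_1\times R$, compute
$$(a,\tilde h,w')=\Phi(g,b,w),\qquad(\tilde g,b',w'')=\Phi^{-1}(a,h,w'),$$
and output $(\tilde g,\tilde h,b',w'')$. By (3), $\tilde h\in\mathcal N_k$. Since $h\notin\mathcal N_k$, (3) also gives $\tilde g\notin\mathcal N_{k-1}$, so $\tilde g\in\mathcal N_k$. Both steps can be undone in polynomial time, so this is the required efficient injection. ∎

## 5. Stanley's inequality has slack

Assume $N_{k-1}N_{k+1}>0$. By (F1) there is an efficient bijection
$$(\mathcal N_{k-1}\setminus\mathcal U_{k-1})\times(\mathcal N_{k+1}\setminus\mathcal D_{k+1})\ \longrightarrow\ (\mathcal N_k\setminus\mathcal D_k)\times(\mathcal N_k\setminus\mathcal U_k).\tag{4}$$
Let $X\subseteq\mathcal N_{k-1}\times\mathcal N_{k+1}$ and $Y\subseteq\mathcal N_k\times\mathcal N_k$ be the complements of its domain and its image. Then $|Y|-|X|=\varphi$.

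**Lemma 8.** $|X|\le\left(1-\dfrac1{2n^4}\right)|Y|$.

A better constant follows from the cover frequency inequalities of [Vir26]. We give a direct proof from (2).

*Proof.* Write $a,b,c$ for $N_{k-1},N_k,N_{k+1}$. Put $\rho=ac/b^2\le1$ and $\mu=n+1-k$.

Add to $P$ a new maximal element that covers only $x$. This multiplies $N_j$ by $n+1-j$. Let $V$ be the set of old elements above $x$. In the new poset, $U_j^V=(n-j)U_j$. So (2) gives
$$\frac{\mu\,U_{k-1}}{(\mu+1)a+\mu b}\le\frac{(\mu-1)U_k}{\mu b+(\mu-1)c}.$$
We have $\mu b+(\mu-1)c\ge\rho\,\frac ba\,\big(\mu a+(\mu-1)b\big)$. Substituting this, and using $b\le na$ from (F3), we obtain
$$\rho\,b\,U_{k-1}\le\left(1-\frac{a}{\mu^2a+\mu(\mu-1)b}\right)aU_k\le(1-n^{-3})\,aU_k.\tag{5}$$
The dual statement is $\rho\,b\,D_{k+1}\le(1-n^{-3})\,cD_k$. Equivalently,
$$aD_{k+1}\le(1-n^{-3})\,bD_k.\tag{6}$$

Put $F=bD_k+aU_k$ and $G=bU_{k-1}+aD_{k+1}$. By (F1), $b-a=D_k-U_{k-1}$ and $b-c=U_k-D_{k+1}$. Therefore
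$$\varphi=b(b-a)+a(b-c)=F-G .$$
By (5) and (6), $\rho G\le(1-n^{-3})F$. Also $G\le F\le b^2+ab\le(n+1)b^2$, and $1-\rho=\varphi/b^2$. Hence
$$n^{-3}F\le F-\rho G=\varphi+(1-\rho)G\le(n+2)\varphi\le2n\varphi .$$
Finally, $|Y|=bD_k+(b-D_k)U_k\le F$, because $b-D_k=a-U_{k-1}\le a$. So $\varphi\ge|Y|/(2n^4)$. ∎

## 6. From slack to injections

Consider a family of sets $X_z\subseteq\Sigma^\ell$ indexed by instances $z$. The alphabet $\Sigma$ and the length $\ell$ are computable from $z$ in polynomial time and have size polynomial in $|z|$. Write $X_z(u)$ for the set of members with prefix $u$.

Call the family *approximable* if a randomized algorithm, given $z,u,\varepsilon$, estimates $|X_z(u)|$ within a factor $1+\varepsilon$, with probability at least $3/4$, in time $\mathrm{poly}(|z|,1/\varepsilon)$. The product of two approximable families is approximable. So is a disjoint union of polynomially many sets from approximable families.

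**Proposition 9.** Let $X_z,Y_z\subseteq\Sigma^\ell$ be approximable families. Suppose that $|X_z|\le(1-1/q)|Y_z|$ for a polynomial $q=q(|z|)\ge1$. Then there are injections $X_z\to Y_z$ which, together with their image tests and inverses, have polynomial-size circuits. If prBPP = prP, they can be chosen to be efficient.

*Proof.* We omit $z$. Put $\eta=1/((2\ell+2)q)$ and $\theta=1+\eta$.

*Deterministic estimates.* Let $\kappa=1+\eta/3$, so that $\kappa^2\le\theta$. For $j\ge0$, consider the promise problem with answer YES if $|X(u)|\ge\kappa^j$, and NO if $|X(u)|\le\kappa^{j-1}$. This problem is in prBPP. So it has polynomial-size circuits: amplify the success probability and fix one random string that works for all promised inputs of a given length [Adl78]. If prBPP = prP, it has a polynomial-time algorithm.

Fix such a deterministic procedure, and let $j$ be the least index on which it answers NO. This index is polynomially bounded. If $j=0$, then $X(u)$ is empty, and we put $e_X(u)=0$. Otherwise $\kappa^{j-2}<|X(u)|<\kappa^j$, and we put $e_X(u)=\kappa^j$. In all cases
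$$|X(u)|\le e_X(u)\le\theta\,|X(u)| .$$
Define $e_Y$ in the same way.

*Consistent bounds.* Put
$$A(u)=\big\lfloor\theta^{\ell-|u|}e_X(u)\big\rfloor,\qquad B(u)=\big\lceil\theta^{|u|-\ell-1}e_Y(u)\big\rceil .$$
On words of length $\ell$ these are the indicator functions of $X$ and $Y$. For shorter words we have $\theta e_X(u)\ge\sum_ie_X(ui)$ and $e_Y(u)/\theta\le\sum_ie_Y(ui)$. Floors are superadditive and ceilings are subadditive, so
$$A(u)\ge\sum_{i\in\Sigma}A(ui),\qquad B(u)\le\sum_{i\in\Sigma}B(ui).\tag{7}$$
Since $\theta^{2\ell+2}(1-1/q)\le e^{1/q}(1-1/q)\le1$, the empty word satisfies
$$A(\varnothing)\le\theta^{\ell+1}|X|\le\theta^{-\ell-1}|Y|\le B(\varnothing).\tag{8}$$

*Ranking.* Give the empty word the integer interval $[0,A(\varnothing))$. Recursively, give the children $ui$ of $u$ consecutive intervals of lengths $A(ui)$, starting at the left end of the interval of $u$. By (7) they fit inside it. Each member of $X$ receives its own integer. This defines an injection $X\to[0,A(\varnothing))$. It is computed and inverted, and its image is tested, by descending the tree.

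*Unranking.* Given an integer $j\in[0,B(u))$, let $i$ be the letter with
$$\sum_{i'<i}B(ui')\le j<\sum_{i'\le i}B(ui').$$
It exists by (7). Subtract the left-hand sum from $j$ and pass to $ui$. Starting from the empty word, this process ends at a member of $Y$ with $j=0$. The original integer is the sum of the subtracted amounts, and these depend only on the final word. So we have an injection $[0,B(\varnothing))\to Y$ and its inverse. To test its image, compute this sum and run the process on it.

By (8) the two injections can be composed. Every operation takes polynomial time and uses polynomially many values of $e_X$ and $e_Y$. ∎

**Lemma 10.** The numbers $N_j(P,x)$ and $e(P)$ have fully polynomial randomized approximation schemes.

*Proof.* By (F2) we may assume $N_j>0$ and $n\ge2$. Choose $1\le p<n$ with $j\in\{p,p+1\}$. By (F3), $\mathcal N_j$ has density at least $1/(n+1)$ in $\mathcal N_p\cup\mathcal N_{p+1}$. So Corollary 6(a), with rejection, gives an almost uniform sampler for $\mathcal N_j$.

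Fixing and deleting the first element other than $x$ gives a smaller instance of the same problem. The standard reduction from counting to sampling for self-reducible problems [JVV86] now applies. Finally, $e(P)$ is $N_1$ for the poset obtained by adding a new minimum $x$. ∎

**Proof of Theorem 2.** We may assume $N_{k-1}N_{k+1}>0$. Write linear extensions as words in the alphabet $P$.

Consider the extensions with $x$ at a prescribed position and a prescribed element $v$ on a prescribed side next to it. Fix a prefix consistent with these requirements and with the order of $P$. If the prefix reaches one of the two prescribed positions, extend it to cover both. The number of completions is then zero or $e(P')$ for a subposet $P'$. Otherwise, delete the prefix and apply (F4). The number of completions is then zero or of the form $N_{j'}(P',x')$. By Lemma 10, these sets are approximable.

Each of $\mathcal N_j$, $\mathcal U_j$, $\mathcal D_j$, $\mathcal N_j\setminus\mathcal U_j$ and $\mathcal N_j\setminus\mathcal D_j$ is a disjoint union of at most $n$ such sets. Moreover,
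$$X=(\mathcal U_{k-1}\times\mathcal N_{k+1})\ \sqcup\ \big((\mathcal N_{k-1}\setminus\mathcal U_{k-1})\times\mathcal D_{k+1}\big),$$
$$Y=(\mathcal D_k\times\mathcal N_k)\ \sqcup\ \big((\mathcal N_k\setminus\mathcal D_k)\times\mathcal U_k\big).$$
So $X$ and $Y$ are approximable. Lemma 8 and Proposition 9 give an injection $X\to Y$. Its union with (4) is the required injection, and $\varphi$ counts the pairs outside its image. ∎

**Proof of Theorem 3.**

(i) Partition the linear extensions of $P$ into four sets:

- $\mathcal A$, where $x$ precedes both $y$ and $z$;
- $\mathcal B$, where the order is $z,x,y$;
- $\mathcal C$, where the order is $y,x,z$;
- $\mathcal D$, where $x$ follows both $y$ and $z$.

We need an injection
$$(\mathcal A\cup\mathcal B)\times(\mathcal A\cup\mathcal C)\ \longrightarrow\ (\mathcal A\cup\mathcal B\cup\mathcal C\cup\mathcal D)\times\mathcal A .$$
Use the identity on $(\mathcal A\cup\mathcal B)\times\mathcal A$, and exchange the coordinates on $\mathcal A\times\mathcal C$. It remains to inject $\mathcal B\times\mathcal C$ into $\mathcal D\times\mathcal A$.

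Fishburn's strict form of the XYZ inequality [Fis84] gives, for pairwise incomparable $x,y,z$,
$$|\mathcal B|\,|\mathcal C|\le\left(\frac{n-1}{n+1}\right)^2|\mathcal A|\,|\mathcal D| .$$
Each of the four sets is the set of linear extensions of a poset, so it is approximable by Lemma 10. Apply Proposition 9 with $q=n$.

(ii) Huh, Schröter and Wang [HSW22] proved that $I_{k-1}I_{k+1}\le\frac k{k+1}I_k^2$ for the numbers of independent sets of any matroid. Encode forests by their indicator vectors. The $j$-edge forests with a given prefix, if there are any, correspond to the bases of a minor of a truncation of the graphic matroid.

Anari, Liu, Oveis Gharan and Vinzant [ALOV19] gave a fully polynomial randomized approximation scheme for the number of bases of any matroid with an independence oracle. So these families are approximable. Apply Proposition 9 with $q$ equal to the number of edges plus one. ∎
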